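# Sublinear proximity for integer programs with bounded subdeterminants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cook, Gerards, Schrijver and Tardos proved in 1986 that every optimal solution of the linear relaxation of a feasible integer program is within ℓ∞-distance $n\Delta$ of an optimal integer solution. Here $n$ is the number of variables and $\Delta$ bounds the subdeterminants. For integral right-hand sides, it has been open whether the linear dependence on $n$ is necessary. We show that it is not: the distance is $O(\Delta^7n^{0.99})$. The same bound holds for Graver basis elements, for the width of lattice-free polyhedra, and for separable convex objectives with integer breakpoints. In standard form the exponent improves to $5/6$, up to logarithmic factors.

## 1. Introduction

Kimura and Nakayama [KN] proved that systems with two unit coefficients per inequality are *neighborhood persistent*: every optimal fractional solution is at ℓ∞-distance less than 1 from an optimal integer solution. They showed that this fails just outside their class, and they asked about other systems and about nonlinear objectives. For general integer programs, the question of how large the neighborhood must be is the *proximity problem*.

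### Previous results

Cook, Gerards, Schrijver and Tardos [CGST] proved the bound $n\Delta$, and Hochbaum and Shanthikumar [HS] extended it to separable convex objectives. The bound is tight for fractional right-hand sides.

For integral right-hand sides, Paat, Weismantel and Weltge [PWW] conjectured a bound depending on $\Delta$ alone. The best general bound is $\frac{4n+2}{9}\Delta$, proved for optimal vertices by Celaya, Kuhlmann, Paat and Weismantel [CKPW]; it needs only the minors of order $n-1$. They obtain a corresponding bound for the width of lattice-free polyhedra. Henk, Kuhlmann and Weismantel [HKW] raised the analogous dimension-free questions for this width and for Hilbert bases. For standard-form programs with $r$ equations, the best bound for fixed $\Delta$ is likewise linear in $r$; see Kuhlmann and Xu [KX].

Dimension-free bounds are known in special cases, including:

- $\Delta\le2$ [VC];
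- corner polyhedra [ACHW];
- two nonzero entries per row [FJWY];
- totally unimodular matrices with boundedly many extra rows [A+].

To my knowledge, no general $o(n)$ bound was known for any fixed $\Delta\ge3$.

### New results

**Theorem 1.** *Let $A\in\mathbb Z^{m\times n}$ have all subdeterminants at most $\Delta\ge1$ in absolute value, and let $b\in\mathbb Z^m$. Suppose that $\min\{w^{\mathsf T}x:Ax\le b\}$ has an optimal solution over both $\mathbb R^n$ and $\mathbb Z^n$. Then for every real optimum $x^*$ there is an integer optimum $z^*$ with*
$$\|x^*-z^*\|_\infty=O(\Delta^7n^{0.99}).$$
*Likewise, for every integer optimum $z^*$ there is such a real optimum $x^*$. The implied constant is absolute.*

This follows from a statement about lattices. Let $E$ be a set of $m$ coordinates and let $\Delta\ge2$ be an integer. A lattice $L\subseteq\mathbb Z^E$ of rank $n\ge1$ is *$\Delta$-modular* if the $n\times n$ minors of a basis matrix are at most $\Delta$ in absolute value. With $C_0$ a sufficiently large absolute constant, put
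$$Q=\lceil C_0\Delta\log_2(2n\Delta)\rceil,\qquad \Gamma=\min\{2n\Delta,\ Q^7n^{71/72},\ Q^8m^{5/6}\}.$$
Considering $\Delta\le n$ and $\Delta>n$ separately gives $\Gamma=O(\Delta^7n^{0.99})$.

**Theorem 2.** *Let $L$ be $\Delta$-modular, and let $v\ge0$ lie in its real span. If $v_e\ge\Gamma$ for a coordinate $e$, then there is $z\in L$ with*
$$0\le z\le\lceil v\rceil\qquad\text{and}\qquad 0<z_e\le v_e/2 .$$

**Corollary 3.** *Let $L$ be $\Delta$-modular with real span $V$.*

1. *Let $f(x)=\sum_if_i(x_i)$, where each $f_i:\mathbb R\to\mathbb R\cup\{\infty\}$ is closed, convex and piecewise linear, with integer breakpoints and integer or infinite domain endpoints. Suppose $f$ attains a finite minimum on both $V$ and $L$. Then every minimizer on either set is at ℓ∞-distance less than $\Gamma$ from a minimizer on the other.*
2. *Every Graver element of $L$ has ℓ∞-norm less than $\Gamma$. (These are the nonzero vectors that are not sums of two nonzero sign-compatible lattice vectors.)*
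3. *Suppose $L=A\mathbb Z^n$ and $b$ is integral. If $\{x:Ax\le b\}$ is nonempty and contains no integer point, then it has width less than $\Gamma$ in the direction of a nonzero row of $A$.*
4. *Consider a standard-form integer program $Ax=b$, $x\ge0$, with a finite linear optimum. Suppose $A$ has full row rank $r$ and its $r\times r$ minors are at most $\Delta$ in absolute value. Then every optimal vertex of the relaxation is within ℓ∞-distance $O\big(\Delta^8(r+\Delta)^{5/6}\log^8(r+\Delta)\big)$ of an integer optimum.*

These bounds are sublinear for every fixed $\Delta$, and also when $\Delta$ is a small power of the dimension. They do not prove the dimension-free conjecture. The exponents have not been optimized.

### Outline

The vector $v$ is a nonnegative combination of small lattice vectors. The difficulty is that each of them may exceed $\lceil v\rceil$ somewhere. In Section 4 we select many of them whose *supports* fit under $\lceil v\rceil$ together.

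If we ignore the coordinates in a few of these supports, the determinant bound lets us split most of the vectors into $0/1$ pieces. The sunflower method then selects pieces whose errors cancel exactly on rarely used coordinates and approximately on all others. In Section 6 we add up many such selections. A Nash equilibrium arranges that every coordinate carrying an error also receives enough positive mass to absorb it.

## 2. Preliminaries

We regard the coordinates of a rational subspace $W\subseteq\mathbb R^E$ as linear functionals on $W$. A *coordinate basis* is a set $B$ of coordinates forming a basis of the dual space. Its *tableau* $(t_{ib})$ is defined by $x_i=\sum_{b\in B}t_{ib}x_b$ for $x\in W$. We write $W|S$ for the projection to $\mathbb R^S$.

For $V=\operatorname{span}L$, put
$$\operatorname{rk}S=\dim V|S,\qquad Z(S)=\{x\in V:x_S=0\}.$$

Let $\delta(W)$ be the largest absolute maximal minor of a basis matrix of $W\cap\mathbb Z^E$, with $\delta(0)=1$. Then $\delta(V)\le\Delta$, and
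$$\delta(W)\ \ge\ \delta(W|S)\cdot\delta(\{x\in W:x_S=0\}).\tag{1}$$
To see this, extend a lattice basis of the last space to a lattice basis of $W$. The resulting matrix is block triangular, and the added vectors project to a basis of a finite-index sublattice of $(W|S)\cap\mathbb Z^S$. Multiplying maximal minors of the two diagonal blocks gives (1).

In particular, neither projecting nor setting coordinates to zero increases $\delta$. We use three facts about spaces with $\delta(W)\le\Delta$.

**(F1)** Every nonzero minor of a tableau has absolute value in $[1/\Delta,\Delta]$. By Cramer's rule, it is a ratio of two maximal minors.

**(F2)** Let $W$ be spanned by a $\Delta$-modular lattice. Every $x\in W$ is a nonnegative combination of at most $\dim W$ lattice vectors that have entries at most $\Delta$ in absolute value, are sign-compatible with $x$, and vanish where $x$ does. This follows from Carathéodory's theorem and Cramer's rule, as in [CGST].

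If $x_e>0$, choose one of these vectors $c$ with $c_e>0$, with probability proportional to its coefficient. Those coefficients sum to at least $x_e/\Delta$, so
$$\Pr(c_i\ne0)\le\Delta|x_i|/x_e.\tag{2}$$

**(F3)** If $\dim W=d$, the coordinates define at most $2\Delta^2d^2$ distinct nonzero functionals on $W$. This follows from Lee, Paat, Stallknecht and Xu [LPSX, Theorem 2].

A *$p$-random subset* contains each element independently with probability $p$. A nonempty set family is *$\kappa$-spread* if every set $Y$ is contained in at most a $\kappa^{-|Y|}$ fraction of its members. Besides standard probabilistic inequalities, we use the following results.

- **Spread lemma** ([ALWZ]; in this form, [MNSZ, Theorem 1.2]). There is an absolute constant $C$ such that, for $k\ge2$ and $p\ge C(\log k)/\kappa$, a $p$-random set contains a member of any given $\kappa$-spread family of sets of size at most $k$ with probability at least $0.9$.
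- **Base packing** [E]. A matroid on $J$ has $a$ disjoint bases if $|J\setminus S|\ge a(\operatorname{rk}J-\operatorname{rk}S)$ for all $S\subseteq J$.
- **Symmetric equilibria** [N]. A finite symmetric two-player game has a mixed strategy supported on best responses to itself.

## 3. Consequences of Theorem 2

Changing signs of coordinates preserves $\Delta$-modularity, so Theorem 2 applies in every orthant.

*Proof of Corollary 3.*

*Part 1.* Let $x$ and $z$ minimize $f$ on $V$ and $L$. Change signs so that $v=x-z\ge0$. If some $v_e\ge\Gamma$, take $g\in L$ from Theorem 2.

For $g_i>0$, let $\alpha_i$ be the slope of $f_i$ on $[\lceil x_i\rceil-1,\lceil x_i\rceil]$. Since $z_i+g_i\le\lceil x_i\rceil$, for small $\varepsilon>0$ we have
$$f(z+g)-f(z)\le\sum\alpha_ig_i,\qquad f(x-\varepsilon g)-f(x)=-\varepsilon\sum\alpha_ig_i.$$
Both left sides are nonnegative. Hence both $z+g$ and $x-\varepsilon g$ are minimizers.

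Replacing $z$ by $z+g$ decreases $\sum_i\lfloor|x_i-z_i|\rfloor$. Replacing $x$ by $x-\varepsilon g$ decreases $\|x-z\|_1$. Choosing $z$, respectively $x$, to minimize the relevant quantity proves the claim.

*Part 2.* Apply Theorem 2 with $v\in L$. The vectors $z$ and $v-z$ are nonzero and sign-compatible.

*Part 3.* Increase the entries of $b$ cyclically, one unit at a time, until an integer point $z$ first appears. Let $i$ be the last entry increased and $b'$ the right-hand side just before that step. Then $A_iz=b_i'+1$, and $A_i\ne0$.

Suppose $Ax\le b$ and $A_i(z-x)\ge\Gamma$. Theorem 2, applied to $A(x-z)$, gives $g\in\mathbb Z^n$ with $A_ig\le-1$ and $A(z+g)\le\max(Az,\lceil Ax\rceil)$. Then $A(z+g)\le b'$, a contradiction. So $0\le b_i-A_ix<\Gamma$ on the polyhedron.

*Part 4.* Some integer optimum has support of size at most $r+\Delta-1$ ([KW, Theorem 4]; see [KX]). Keep only the at most $2r+\Delta$ variables in its support or in that of the vertex.

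The lattice of integer vectors in $\ker A$ is $\Delta$-modular, because its maximal minors are the complementary minors of $A$ divided by their gcd. By (1), this persists after the other variables are set to zero. Translate by the integer optimum and apply part 1. ∎

Theorem 1 is part 1 for $L=\{(x,Ax):x\in\mathbb Z^n\}$, with the constraints encoded in the domains of the $f_i$.

The rest of the paper proves Theorem 2. We delete zero and repeated coordinates, keeping $e$. The coordinates are then distinct on $V$, and $m\le2\Delta^2n^2$ by (F3).

Let $q$ be the power of two with $\Delta\le q<2\Delta$. We use freely that $Q$ exceeds any required absolute constant times $q\log(2m)$.

## 4. Reduction to a family of small vectors

The main step is the following proposition, proved in Section 6.

**Proposition 4.** *Let $c^1,\dots,c^N\in L$ have entries in $\{0,\dots,\Delta\}$, with $c^s_e>0$ for all $s$. Repetitions are allowed. Put $d_i=|\{s:c^s_i>0\}|$. Assume one of the following:*

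- **(A)** *$N\le n$ and $N\ge Q^{130}\sigma^8$, where $\sigma=\lceil n/N\rceil$;*
- **(B)** *$N\le m$ and $N\ge Q^{40}\sigma^2$, where $\sigma=\lceil m/N\rceil$.*

*Then there is $z\in L$ with $z_e>0$ and $0\le z_i\le2d_i$ for all $i$, such that $z_i\le d_i$ whenever $d_i\le1$.*

To apply it in case (A), we must limit the number of coordinates on which $v$ is small. Initially there may be about $n^2$ of them.

**Lemma 5.** *Let $V'\subseteq\mathbb R^{J\cup\{e\}}$, where $e\notin J$, satisfy $\delta(V')\le\Delta$ and $\dim V'\le n$. Suppose the coordinates in $J$ are distinct on $V'$ and form $a$ disjoint coordinate bases. Suppose also that some $x\in V'$ has $\|x_J\|_\infty\le1$ and $x_e\ge n\Delta/\mu$, where $\mu\ge1$. Then $a\le3\cdot10^6\Delta^{10}\mu^6$.*

*Proof.* In this proof, $\operatorname{rk}$ and $Z$ refer to $V'$. Suppose $a$ is larger than claimed.

Draw $t=\lceil n/(8\mu^2)\rceil$ independent vectors $c^s$ as in (2), and let $F_s=J\cap\operatorname{supp}c^s$. Each $i\in J$ lies in $F_s$ with probability at most $\mu/n$. Independently, choose one of the $a$ bases uniformly and call it $B$.

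Put $W=Z(J\setminus\bigcup_sF_s)$. Partition $J$ into classes of coordinates that are equal on $W$. Call a class *small* if it has at most $\ell=2178\Delta^8\mu^4$ elements. Put $A_s=J\setminus\bigcup_{s'\ne s}F_{s'}$, and call the coordinates in $F_s\cap A_s$ *private* to $s$.

The private coordinates of $s$ have rank $\operatorname{rk}A_s-\operatorname{rk}(A_s\setminus F_s)$ on $W$. This is at most the number of elements of $F_s$ in a fixed basis of $A_s$. Since $A_s$ and $F_s$ are independent, its expectation is at most $\mu$. So with probability at least $7/8$ the rank is at most $8\mu$.

In that event, (F3) shows that at most $128\Delta^2\mu^2\ell\le a/8$ private coordinates of $s$ lie in small classes. The basis $B$ meets them with probability at most $1/8$. Moreover, the expected number of non-private coordinates in $B\cap F_s$ is at most $n(t-1)(\mu/n)^2\le1/8$.

We can therefore fix an outcome in which, for at least $t/2$ indices $s$, every coordinate of $B\cap F_s$ is private and lies in a class that is not small.

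Choose a coordinate basis $B_0\subseteq B$ of $W$, and a maximal independent subset $G$ of $J\setminus\bigcup_sF_s$. Then $B_0\cup G$ is a coordinate basis of $V'$. Let $(t_{ib})$ be its tableau.

Since $c^s\in W$ and $c^s_e\ne0$, each $s$ has some $b\in B_0\cap F_s$ with $t_{eb}\ne0$. We thus obtain a set $B_1\subseteq B_0$ of at least $t/2$ coordinates $b$ with $t_{eb}\ne0$ whose classes $P_b$ are not small. For $i\in P_b$, the tableau reads
$$x_i=x_b+\sum_{g\in G}t_{ig}x_g.$$

Replace each $b\in B_1$ by an arbitrary $i(b)\in P_b$. This gives another coordinate basis, in which the coefficient of $x_g$ in $x_e$ is
$$t_{eg}-\sum_{b\in B_1}t_{eb}\,t_{i(b)g}.$$
By (F1), this lies in $[-\Delta,\Delta]$ for all choices. Each summand can be made zero by taking $i(b)=b$, and a nonzero summand has absolute value at least $\Delta^{-2}$. Hence column $g$ has a nonzero entry in at most $2\Delta^3$ of the classes $P_b$.

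Some $P_b$ therefore involves at most $2\Delta^3n/(t/2)\le32\Delta^3\mu^2$ columns of $G$. Its rank is at most $33\Delta^3\mu^2$. By (F3), $|P_b|\le\ell$, a contradiction. ∎

**Lemma 6.** *Let $v\in V$ be nonnegative, with $v_e=M=n/\rho>Q$ and $\rho\ge1$. There is $x\in V$ with $0\le x\le v$ and $x_e\ge M/2$ such that at most $2Q^{23}\rho^6n$ coordinates satisfy both $x_i>0$ and $v_i\le Q$.*

*Proof.* Put $a=\lceil Q^{23}\rho^6\rceil$ and $E_0=\{i:v_i\le Q\}$. Choose $J\subseteq E_0$ to maximize $|J|-a\operatorname{rk}J$. Comparison with $E_0$ gives $|E_0\setminus J|\le an$. Comparison with subsets of $J$, together with base packing, shows that $J$ contains $a$ disjoint bases of itself.

It suffices to show that $\max\{x_e:x\in Z(J),\ 0\le x\le v\}\ge M/2$. By linear programming duality, $Z(J)$ has a coordinate basis $B$ for which this maximum equals $\sum_{b\in B}\max(t_{eb},0)v_b$. Let $v'\in Z(J)$ agree with $v$ on $B$. If the maximum were less than $M/2$, then $u=v-v'$ would satisfy
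$$u\in Z(B),\qquad\|u_J\|_\infty\le Q,\qquad u_e>M/2.$$

Since $V=Z(J)\oplus Z(B)$, projection maps $Z(B)$ isomorphically onto $V|J$. So Lemma 5 applies to the projection of $Z(B)$ onto $e$ and the $a$ bases, with the vector $u/Q$ and $\mu=2Q\Delta\rho$. It gives $a<Q^{23}\rho^6$, a contradiction. ∎

*Proof of Theorem 2 from Proposition 4.* If $v_e\ge2n\Delta$, some vector $c$ in (F2) has $c_e>0$ and coefficient at least 2. Take $z=c$. So assume $v_e<2n\Delta$. We may scale $v$ down whenever convenient.

Suppose $v_e=M$, and $x\in V$ satisfies $0\le x\le v$ and $x_e\ge M/2$. Draw $2N$ independent vectors from $x$ as in (2). Put
$$\tau_i=\max(1,\lfloor v_i/4\rfloor),\qquad p=48N\Delta/M.$$
The number $D_i$ of sampled supports containing $i$ is binomial with mean at most $p(\tau_i+1)/3$. Hence
$$\mathbb E(D_i-\tau_i)^+\le\mathbb E\binom{D_i}{\tau_i+1}\le p^{\tau_i+1}.$$
Suppose that
$$\sum_{i:\,x_i>0}p^{\tau_i+1}\le N.\tag{3}$$
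Then in some outcome we can delete $N$ vectors so that the remaining $N$ satisfy $d_i\le\tau_i$ for all $i$. Also $d_i=0$ wherever $v_i=0$.

If (A) or (B) holds, the vector $z$ from Proposition 4 is as required. Indeed, $d_i\le1$ gives $z_i\le\lceil v_i\rceil$, while $d_i\ge2$ gives $z_i\le2d_i\le v_i/2$. The latter case includes $i=e$. It remains to choose the parameters.

*Case $v_e\ge Q^7n^{71/72}$.* Since $v_e<2n\Delta$, we have $n\ge Q^{365}$. Define $\rho\ge1$ by $n=Q^{365}\rho^{72}$, and scale $v$ down so that $M=n/\rho$. Take $x$ from Lemma 6, and put $N=\lceil n/(Q^{26}\rho^8)\rceil$. Then $p\le1/2$, and the left side of (3) is at most
$$2Q^{23}\rho^6np^2+m2^{-Q/4}\le\frac{4\cdot48^2\Delta^2}{Q^3}N+\frac12\le N.$$
Also $\sigma\le2Q^{26}\rho^8$ and $N\ge Q^{339}\rho^{64}$, so (A) holds.

*Case $v_e\ge Q^8m^{5/6}$.* Now $v_e<2n\Delta$ forces $m\ge Q^{42}$. Take $x=v$ and $N=\lceil Q^{14}m^{2/3}\rceil\le m$. Then $mp^2\le2\cdot48^2\Delta^2N/Q^2\le N$, which gives (3). Also $N^3\ge Q^{42}m^2$, which gives (B). ∎

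## 5. Three tools

From now on, $c^1,\dots,c^N$ are as in Proposition 4, and $F_s=\operatorname{supp}c^s$.

### Splitting a vector

For $X\subseteq E$, call $s$ *$X$-regular* if
$$\delta\big(\{x\in V|(E\setminus X):\operatorname{supp}x\subseteq F_s\}\big)=1.$$
Put $\varphi(X)=\log_2\delta(V|(E\setminus X))$. By (1), $\varphi$ is nonincreasing and takes values in $[0,\log_2\Delta]$. Moreover,
$$\varphi(X\cup F_s)\le\varphi(X)-1\quad\text{if $s$ is not $X$-regular.}\tag{4}$$

For each $X$, fix a coordinate basis $I\subseteq X$ of $Z(E\setminus X)$. Put $E_X=(E\setminus X)\cup I$ and
$$L_X=\{y\in V:y_i\in\mathbb Z\text{ for all }i\in E_X\}.$$
Projection to $E_X$ maps $V$ isomorphically onto $V|(E\setminus X)\times\mathbb R^I$. In particular, $E_X$ contains a coordinate basis of $V$, so $|L_X/L|\le\Delta$.

**Lemma 7.** *If $s$ is $X$-regular, then $c^s=\sum_{l\in\mathbb Z_q}y^{s,l}$, where each $y^{s,l}\in L_X$ is supported in $F_s\cup X$, has entries in $\{0,1\}$ outside $X$, and satisfies*
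$$\|y^{s,l}-c^s/q\|_\infty\le Q^2.$$

The proof uses Rothvoss's idea of projecting a Gaussian vector [R], together with a divergence formula as in [MW].

*Proof.* Let $W=Z(E_X\setminus F_s)$. Then $c^s\in W$ and $\delta(W|E_X)=1$. For $y\in W\cap L_X$, consider the polytope
$$P=\{x\in W:\lfloor y_i/2\rfloor\le x_i\le\lceil y_i/2\rceil\text{ for all }i\in E_X\}.$$
The tableaux of $W|E_X$ are integral, so the vertices of $P$ lie in $L_X$.

We claim that some vertex $y'$ satisfies $\|y'-y/2\|_\infty\le Q^2/2$. Given the claim, split $y$ into $y'$ and $y-y'$. Start with $c^s$ and repeat to depth $\log_2q$. Each resulting piece differs from $c^s/q$ by at most $\frac{Q^2}2(1+\frac12+\cdots)\le Q^2$. On $E_X$, its entries are roundings of $c^s_i/q\in[0,1]$. This proves the lemma.

To prove the claim, start at $x=y/2$. Let $d$ be the dimension of the smallest face of $P$ containing the current point $x$. The direction space of this face is obtained from $V$ by setting coordinates to zero. Identify it with $\mathbb R^d$ through a coordinate basis $B\subseteq E_X$. Its tableau satisfies (F1). If $d\le3$, move to any vertex of the face; this changes each coordinate by at most $3\Delta$.

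If $d\ge4$, choose $j=\lfloor d/4\rfloor\ge d/8$ tableau rows greedily, each as far as possible from the span of its predecessors. By Cauchy–Binet, their Gram determinant is at most $2^d\Delta^2$. Let $Y$ be their orthogonal complement, so $\dim Y\ge3d/4$. By the greedy choice, every tableau row has a projection onto $Y$ of length at most $(2^d\Delta^2)^{1/(2j)}\le16\Delta$.

The polytope $P_0=\{u\in Y:x\pm u\in P\}$ is symmetric and has Euclidean radius at most $\sqrt d/2$. Let $\Pi$ be the nearest-point map onto $P_0$, and let $g$ be a centered Gaussian on $Y$ with covariance $64$ times the identity.

Almost everywhere, the derivative of $\Pi$ is the orthogonal projection onto the direction space of the smallest face containing $\Pi(g)$. So $\operatorname{div}\Pi(g)$ is the dimension of that face. Gaussian integration by parts gives
$$64\,\mathbb E\operatorname{div}\Pi(g)=\mathbb E\langle g,\Pi(g)\rangle\le8\sqrt d\cdot\sqrt d/2.$$
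With probability at least $3/4$, the face therefore has dimension at most $d/4$.

Each of the $m$ coordinates of $\Pi(g)$ is an odd, $16\Delta$-Lipschitz function of $g$. By Gaussian concentration, all of them are $O(\Delta\sqrt{\log 2m})$ with probability at least $3/4$.

Fix $u=\Pi(g)$ with both properties. The constraints of $P_0$ that are tight at $u$ have rank at least $d/2$. Each corresponds to a constraint of $P$ that is tight at $x+u$ or at $x-u$. So one of these two points lies in a face of dimension at most $3d/4$. Move there and repeat.

After $O(\log2n)$ steps we reach a vertex. The total displacement is $O(\Delta\log(2n)\sqrt{\log2m})\le Q^2/2$. ∎

### Cancelling errors

The use of sunflowers among sets with equal sums goes back to Erdős and Sárközy [ES]. We need a version that also controls approximate errors.

**Lemma 8.** *Let $2\le k\le m$ and $|\mathcal S|\ge Q^2k$. For $s\in\mathcal S$ and $l\in\mathbb Z_q$, let $\varepsilon^{s,l}\in[-Q^2,Q^2]^E$, and let $\gamma^{s,l}$ belong to an abelian group. Assume that $\sum_l\varepsilon^{s,l}=0$ and $\sum_l\gamma^{s,l}=0$ for each $s$. Assume also that the tuple $(\sum_{s\in A}\gamma^{s,l})_l$ takes at most $2^{k/2-1}$ values over the $k$-subsets $A\subseteq\mathcal S$.*

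*Then there are $G\subseteq\mathcal S$ with $|G|\ge k$ and a map $l:G\to\mathbb Z_q$ such that, for every $a\in\mathbb Z_q$,*
$$\sum_{s\in G}\gamma^{s,l(s)+a}=0,\qquad\Big\|\sum_{s\in G}\varepsilon^{s,l(s)+a}\Big\|_\infty\le Q^4\sqrt k.$$

*Proof.* By Hoeffding's inequality for sampling without replacement, at least half of the $k$-subsets $A$ satisfy
$$\Big\|\sum_{s\in A}\varepsilon^{s,l}-\frac k{|\mathcal S|}\sum_{s\in\mathcal S}\varepsilon^{s,l}\Big\|_\infty\le Q^2\sqrt{2k\ln(4mq)}\quad\text{for all }l.\tag{5}$$
Among these, choose a family $\mathcal H$ with a common tuple of $\gamma$-sums that contains at least a $2^{-k/2}$ fraction of all $k$-subsets.

Put $\kappa=Q^2/2$. Let $Y$ be inclusion-maximal among the sets contained in at least $\kappa^{-|Y|}|\mathcal H|$ members of $\mathcal H$. At most a $Q^{-2|Y|}$ fraction of all $k$-subsets contain $Y$, so $|Y|\le k/2$. By maximality, the family $\{A\setminus Y:Y\subseteq A\in\mathcal H\}$ is $\kappa$-spread.

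Partition $\mathcal S$ randomly into $2q$ parts. By the spread lemma, in some outcome at least $q$ parts contain a member of this family. We obtain sets $A_l\in\mathcal H$, for $l\in\mathbb Z_q$, that contain $Y$ and have pairwise disjoint petals $A_l\setminus Y$. Let $G$ be the union of the petals, and put $l(s)=l$ on $A_l\setminus Y$. Then $|G|\ge qk/2\ge k$.

Each $s\in Y$ contributes zero when summed over all $l$. Since the sets $A_l$ have the same tuple of sums,
$$\sum_{s\in G}\gamma^{s,l(s)+a}=\sum_l\sum_{s\in A_l}\gamma^{s,l+a}=\sum_l\sum_{s\in A_0}\gamma^{s,l+a}=0.$$
The first equality also holds for $\varepsilon$. Apply (5) to each $A_l$. The mean terms cancel, leaving an error of at most $qQ^2\sqrt{2k\ln(4mq)}\le Q^4\sqrt k$. ∎

### Parts of a random partition

The next inequality is of the Brascamp–Lieb type studied by Carlen, Lieb and Loss [CLL].

**Lemma 9.** *Assign the elements of a finite set independently and uniformly to parts $P_1,\dots,P_T$, where $T\ge2$. Let $\omega_1,\dots,\omega_T$ be further independent random variables. If each event $\mathcal E_t$ is determined by $(P_t,\omega_t)$, then*
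$$\Pr\Big(\bigcap_t\mathcal E_t\Big)\le\prod_t\Pr(\mathcal E_t)^{1/5}.$$

*Proof.* Put $\psi(a,b)=a\ln(a/b)-a+b$. For $a\in[0,1]$,
$$\psi(1-a,1-1/T)\le2(a-1/T)^2\le4\psi(a,1/T).$$
So every distribution $\nu$ on $[T]$ satisfies
$$\sum_t\mathrm{KL}\big(\mathrm{Ber}(\nu_t)\,\|\,\mathrm{Ber}(1/T)\big)\le5\,\mathrm{KL}(\nu\,\|\,\text{uniform}).$$
By the chain rule and convexity of relative entropy, this extends to any law of the whole assignment. That is, relative to the original laws, the relative entropies of the $T$ parts sum to at most five times that of the assignment.

First fix the $\omega_t$, and take the law of the assignment conditioned on $\bigcap_t\mathcal E_t$. Its relative entropy is $-\ln\Pr(\bigcap_t\mathcal E_t)$, while that of $P_t$ is at least $-\ln\Pr(\mathcal E_t)$. This proves the inequality conditionally. Average over the $\omega_t$, using independence and Jensen's inequality. ∎

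## 6. Proof of Proposition 4

Set
$$k=Q^{32}\sigma^2,\qquad K=Q^{10}\sqrt k,\qquad K'=Q^6k,$$
$$T=Q^3,\qquad\theta=\frac QN,\qquad\theta'=\frac1{2K'}.$$
In both cases (A) and (B), we have $K'\le N/Q^2$ and $\theta K'\le1/Q$.

For a family $\mathcal F\subseteq[N]$, a *$p$-union* is the union of the sets $F_s$ over a $p$-random subset of $\mathcal F$. We say that a member $s$ *contains* $i$ if $i\in F_s$. Let $H$ be the set of coordinates contained in at most $K'$ members of $\mathcal F$, and put
$$\lambda_s(U)=\operatorname{rk}(H\setminus U)-\operatorname{rk}(H\setminus(U\cup F_s)).$$

### 6.1 Pruning

**Lemma 10.** *There is $\mathcal F\subseteq[N]$ with $|\mathcal F|\ge N/2$ such that every $s\in\mathcal F$ satisfies:*

- **(P1)** *for a $\theta$-union $X$, $\Pr(s\text{ is not $X$-regular})\le1/100$;*
- **(P2)** *in case (A), for a $\theta'$-union $U$, $\mathbb E\lambda_s(U)\le4\sigma K'$.*

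*Proof.* Start from $[N]$ and delete violating members one at a time, updating $H$ after each deletion.

No deletion decreases $\mathbb E\varphi(X)$. By (4), deleting a violator of (P1) increases it by at least $\theta/100$. So there are at most $100(\log_2\Delta)/\theta\le N/4$ such deletions.

For (P2), consider $\Phi=\mathbb E[\operatorname{rk}H-\operatorname{rk}(H\setminus U)]\ge0$. With $H$ held fixed, deleting $s$ decreases $\Phi$ by at least $\theta'\,\mathbb E\lambda_s(U)$.

The set $H$ only grows. Insert its elements one at a time, including the initial ones. An insertion that preserves $\operatorname{rk}H$ cannot increase $\Phi$. An insertion of $i$ that raises $\operatorname{rk}H$ increases $\Phi$ by $\Pr(i\in U)\le\theta'K'$. Starting from zero, the total increase is therefore at most $n\theta'K'$. Hence at most $n/(4\sigma)\le N/4$ violators of (P2) are deleted. ∎

Fix this $\mathcal F$ and its set $H$.

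### 6.2 Shared coordinates

In case (A), the set $X$ may contain too many coordinates for us to cancel errors on each one separately. The next lemma writes a piece from Lemma 7, on $H\setminus U$, as a $0/1$ vector plus a correction. The correction lies in a space that does not depend on $s$.

Given $X$ and $U$, put $S=H\setminus U$. Say that $(X,U)$ *separates* $s$ if there is a map $\pi:S\cap F_s\to(S\cap F_s)\setminus X$ with $c^s_{\pi(i)}=c^s_i$ and the following property. For every $y\in V$ supported in $F_s\cup X$, the vector $w(y)\in\mathbb R^S$ given by
$$w(y)_i=\begin{cases}y_i-y_{\pi(i)},&i\in F_s,\\ y_i,&i\notin F_s,\end{cases}\tag{6}$$
belongs to $Z(S\setminus X)|S$. Note that $w$ is linear and $w(c^s)=0$.

**Lemma 11.** *In case (A), let $X$ be a $\theta$-union and $U$ an independent $\theta'$-union. Each $s\in\mathcal F$ is separated with probability at least $1-2Q^{-2}$.*

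*Proof.* Put $W=Z(S\setminus F_s)$. Then $\lambda_s(U)$ is the rank of the coordinates $S\cap F_s$ on $W$. Let $R\subseteq S\cap F_s$ contain one representative of each functional that these coordinates define on $W$. These functionals are nonzero because $c^s\in W$.

We first show that $s$ is separated if
$$R\cap X=\emptyset\qquad\text{and}\qquad\lambda_s(U\cup X)=\lambda_s(U).\tag{7}$$
Let $\pi$ send each coordinate to its representative. Put $W'=Z(S\setminus(F_s\cup X))\supseteq W$. By (7), the projections of $W$ and $W'$ to $(S\cap F_s)\setminus X$ have the same dimension, so they coincide.

Any $y\in V$ supported in $F_s\cup X$ lies in $W'$. Hence some $y'\in W$ agrees with $y$ on $(S\cap F_s)\setminus X$. Then $y-y'\in Z(S\setminus X)$, and its restriction to $S$ is $w(y)$, as required.

It remains to estimate the probability of (7). Put $D=Q^{41}\sigma^3$ and $f=\min(\lambda_s,D)$. By (P2),
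$$\Pr(\lambda_s(U)\ge D)\le Q^{-2}.$$
If $\lambda_s(U)<D$, then $|R|\le2\Delta^2D^2$ by (F3). In that event, $R$ meets $X$ with probability at most $2\Delta^2D^2\theta K'$.

Given $U$, choose $f(U)$ coordinates of $S\cap F_s$ that are independent on $W$. Those outside $X$ remain independent on $W'$. Therefore
$$\mathbb E\big(f(U)-f(U\cup X)\big)^+\le D\theta K'.$$

The set $U\cup X$ is a $\theta''$-union with $0\le\theta''-\theta'\le\theta$. The relative entropy between the underlying random subfamilies is at most $N\theta^2/(\theta'(1-\theta'))\le4Q^2K'/N$. By Pinsker's inequality, the laws of $U\cup X$ and $U$ have total variation distance at most $2Q\sqrt{K'/N}$. Since $f$ takes integer values in $[0,D]$,
$$\Pr\big(f(U\cup X)\ne f(U)\big)\le\mathbb E|f(U\cup X)-f(U)|\le2DQ\sqrt{K'/N}+2D\theta K'.$$
By (A), the probability that (7) fails is at most
$$Q^{-2}+\frac{2Q^{61}\sigma^4}{\sqrt N}+\frac{Q^{123}\sigma^8}N\le2Q^{-2}.\qquad∎$$

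### 6.3 One round

Let $C\subseteq\mathcal F$ have size $4Q^5k$; we choose it in Section 6.4. Let $H_C$ be the set of coordinates contained in fewer than $K$ members of $\mathcal F\setminus C$. Since $K+|C|\le K'$, we have $H_C\subseteq H$.

A round takes a *pool* $P\subseteq\mathcal F$ with $|P|\ge2Q^2k$. It produces a subset $G\subseteq P$ and a lattice vector $z^G$.

**Sampling.** Draw a $\theta$-random subset $\mathcal A\subseteq\mathcal F$, and let $X=\bigcup_{s\in\mathcal A}F_s$. In case (A), also draw independent $\theta'$-unions $U_1,\dots,U_Q$, and put
$$h=\sum_{j=1}^Q\Big[\operatorname{rk}(H_C\setminus U_j)-\operatorname{rk}(H_C\setminus(U_j\cup X))\Big].$$
In case (B), put $h=|H_C\cap X|$. Redraw everything until the following conditions hold:

1. $\mathcal A\cap C=\emptyset$.
2. $h\le Q^3K\sigma$.
3. At least half of the members of $P$ are *good*: they are $X$-regular and, in case (A), separated by every $(X,U_j)$.
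4. In case (A), no coordinate of $H$ lies in all the $U_j$.

A draw succeeds with probability at least $1/2$, for the following reasons.

- Condition 1 fails with probability at most $\theta|C|\le1/Q$.
- Compute $h$ with $\mathcal A\setminus C$ in place of $\mathcal A$; this changes nothing when condition 1 holds. Each coordinate of $H_C$ is then covered with probability at most $\theta K$. In case (A), fixing a basis of each $H_C\setminus U_j$ gives expectation at most $Qn\theta K$. In case (B), the expectation is at most $m\theta K$. Both are at most $Q^2K\sigma$, so the bound in condition 2 fails with probability at most $1/Q$.
- By (P1) and Lemma 11, the expected fraction of members that are not good is at most $1/100+2/Q$. So condition 3 fails with probability at most $1/25$.
- Condition 4 fails with probability at most $m2^{-Q}$.

**Selection.** Split each good member by Lemma 7, and put $\varepsilon^{s,l}=y^{s,l}-c^s/q$. Let the label $\gamma^{s,l}$ consist of the class of $y^{s,l}$ in $L_X/L$ together with:

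- in case (A), for each $j$, the restriction to $H_C\setminus U_j$ of the vector $w(y^{s,l})$ defined by (6) for $s$ and $(X,U_j)$;
- in case (B), the restriction of $\varepsilon^{s,l}$ to $H_C\cap X$.

In both cases $\sum_l\gamma^{s,l}=0$.

The real parts of all labels lie in a common space of dimension at most $h$. In case (A), this is because the $j$th part lies in $V|(H_C\setminus U_j)$ and vanishes outside $X$. A vector of this common space is determined by at most $h$ fixed coordinates.

Consider a sum of $k$ labels. Once its class in $L_X/L$ is fixed, each real coordinate lies in a fixed coset of $\frac1q\mathbb Z$ and has absolute value at most $k(Q^2+2)$. So each has at most $2^Q$ possible values. The number of tuples in Lemma 8 is therefore at most
$$(\Delta\,2^{Qh})^q\le2^{Q^5K\sigma}=2^{k/Q}\le2^{k/2-1}.$$

Apply Lemma 8 to the good members, obtaining $G$ and $l(\cdot)$. Then choose $a\in\mathbb Z_q$ uniformly at random, and output
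$$z^G=\sum_{s\in G}y^{s,l(s)+a}.$$

**Properties of the output.**

**(R1)** $z^G\in L$, because the classes sum to zero.

**(R2)** If $i\in H_C$, then $0\le z^G_i\le|\{s\in G:i\in F_s\}|$.

In case (B), this holds because $z^G_i=\sum_{s\in G}c^s_i/q$. In case (A), choose $j$ with $i\notin U_j$. The corrections (6) sum to zero at $i$. Thus $z^G_i$ is the sum, over those $s\in G$ containing $i$, of the entry of $y^{s,l(s)+a}$ at the corresponding coordinate $\pi(i)\notin X$. Each of these entries is 0 or 1.

**(R3)** For $s\in G$, define the *credit* $u^s_i$ to be $y^{s,l(s)+a}_i$ if $i\notin X$, and $c^s_i/q$ if $i\in X$. Credits lie in $[0,1]$, vanish outside $F_s$, and have mean $c^s_i/q$ over the choice of $a$. By Lemma 8,
$$\Big|z^G_i-\sum_{s\in G}u^s_i\Big|\le Q^4\sqrt k\cdot\mathbf 1[i\in X].$$

**(R4)** For every pool, $\Pr(i\in X)\le2\theta\,|\{s\in\mathcal F\setminus C:i\in F_s\}|$. This follows from condition 1 and the success probability of a draw.

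To *process* a pool with a given $C$, run rounds until fewer than $2Q^2k$ members remain, removing $G$ after each round. The removed members are called *used*. All non-random choices follow fixed rules.

### 6.4 Choosing $C$

Errors are permitted outside $H_C$, and we intend to absorb them using members outside $C$. Those members must therefore be likely to be used. But which members are used depends on $C$. An equilibrium resolves this circularity.

Let $p_s(C)$ be the probability that $s$ is used when a $(1/T)$-random subset of $\mathcal F$ is processed with $C$, conditioned on $s$ belonging to that subset. Counting the unused members gives
$$\sum_{s\in\mathcal F}(1-p_s(C))<2TQ^2k=2Q^5k.\tag{8}$$

Consider the symmetric game whose strategies are the subsets of $\mathcal F$ of size $4Q^5k$, where playing $C$ against $C'$ earns $\sum_{s\in\mathcal F\setminus C}p_s(C')$. Let $\nu$ be a symmetric equilibrium, and put $\bar p_s=\mathbb E_{C\sim\nu}\,p_s(C)$. Call $s$ *reliable* if $\bar p_s\ge1/2$.

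By (8), fewer than $4Q^5k$ members are unreliable. A best response to $\nu$ consists of $4Q^5k$ members with the smallest values of $\bar p_s$. Hence:
$$\text{for every $C$ in the support of $\nu$, all members of $\mathcal F\setminus C$ are reliable.}\tag{9}$$

### 6.5 The final vector

Assign the members of $\mathcal F$ independently and uniformly to $T$ pools. Process pool $t$ with its own independent $C_t\sim\nu$ and its own independent randomness. Let $z$ be the sum of all outputs. By (R1), $z\in L$. Each member is used at most once, so there are at most $N/k$ rounds.

Let $r_i\le d_i$ be the number of reliable members containing $i$.

**Coordinates with $r_i<K$.** By (9), $i\in H_{C_t}$ for every $t$. So (R2) gives $0\le z_i\le d_i$. This covers all coordinates with $d_i\le1$.

**Coordinates with $r_i\ge K$.** Let $Y_t$ be the total credit at $i$ from the reliable members used in pool $t$. By (R3), $\mathbb EY_t\ge r_i/(2qT)$.

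Also, $Y_t$ is at most the number of reliable members of pool $t$ containing $i$. This number is binomial with mean $r_i/T\ge1$, so $\mathbb EY_t^2\le2(r_i/T)^2$. The Paley–Zygmund inequality gives
$$\Pr\Big(Y_t\ge\frac{r_i}{4qT}\Big)\ge\frac1{32q^2}.$$
By Lemma 9, the probability that this event fails for every $t$ is at most $\exp(-T/(160q^2))\le2^{-Q}$. Otherwise the total credit at $i$ is at least $Q^{-4}r_i$. It is always at most $d_i$.

By (R4) and (9), each round has $i\in X$ with probability at most $2\theta r_i$, conditionally on all earlier choices. The number of such rounds is thus stochastically dominated by a binomial variable of mean at most $2Qr_i/k$. By Chernoff's bound, it exceeds $12Qr_i/k+Q$ with probability at most $2^{-Q}$. Otherwise, by (R3), $z_i$ differs from the total credit by at most
$$Q^4\sqrt k\,\Big(\frac{12Qr_i}k+Q\Big)\le13Q^{-5}r_i<Q^{-4}r_i.$$
Here we used $\sqrt k\ge Q^{10}$ and $r_i\ge K=Q^{10}\sqrt k$.

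Since $2m2^{-Q}<1$, there is an outcome in which both estimates hold for all coordinates with $r_i\ge K$. For those coordinates, $0<z_i\le2d_i$.

Finally, every member contains $e$, so $r_e\ge N/2-4Q^5k\ge K$. Hence $z_e>0$. This proves Proposition 4, and with it Theorems 1 and 2. ∎

## 7. Why determinants are needed

The argument of [CGST] uses only that the primitive support-minimal lattice vectors have bounded entries. That hypothesis alone cannot give a sublinear bound. Consider maximizing $t$ subject to
$$0\le x_i\le1\ \ (i\le n),\qquad x_i+x_{i+1}=2y_i\ \ (i<n),\qquad t=\sum_{i=1}^nx_i\le n-1.$$
The forms $x_i$, $x_i+x_{i+1}$ and $\sum_ix_i$ are the rows of an interval matrix, which is totally unimodular. So the primitive support-minimal solutions of the equations have entries in $\{0,\pm1,\pm2\}$.

Nevertheless, the real optimum is $t=n-1$, while integrality forces all $x_i$ to be equal and hence $t=0$. The exponentially large subdeterminants of this system are what inequality (4) excludes.

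## References

- [A+] M. Aprile, S. Fiorini, G. Joret, S. Kober, M. Seweryn, S. Weltge, Y. Yuditsky. Integer programs with nearly totally unimodular matrices: the cographic case. SODA 2025.
- [ACHW] I. Aliev, M. Celaya, M. Henk, A. Williams. Distance-sparsity transference for vertices of corner polyhedra. *SIAM J. Optim.* 31 (2021).
- [ALWZ] R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. *Ann. of Math.* 194 (2021).
- [CGST] W. Cook, A. Gerards, A. Schrijver, É. Tardos. Sensitivity theorems in integer linear programming. *Math. Programming* 34 (1986).
- [CKPW] M. Celaya, S. Kuhlmann, J. Paat, R. Weismantel. Proximity and flatness bounds for linear integer optimization. arXiv:2211.14941.
- [CLL] E. Carlen, E. Lieb, M. Loss. An inequality of Hadamard type for permanents. *Methods Appl. Anal.* 13 (2006).
- [E] J. Edmonds. Lehman's switching game and a theorem of Tutte and Nash-Williams. *J. Res. Nat. Bur. Standards* 69B (1965).
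- [ES] P. Erdős, A. Sárközy. Arithmetic progressions in subset sums. *Discrete Math.* 102 (1992).
- [FJWY] S. Fiorini, G. Joret, S. Weltge, Y. Yuditsky. Integer programs with bounded subdeterminants and two nonzeros per row. FOCS 2021.
- [HKW] M. Henk, S. Kuhlmann, R. Weismantel. On lattice width of lattice-free polyhedra and height of Hilbert bases. arXiv:2110.02893.
- [HS] D. Hochbaum, J. G. Shanthikumar. Convex separable optimization is not much harder than linear optimization. *J. ACM* 37 (1990).
- [KN] K. Kimura, K. Nakayama. Neighborhood persistency of the linear optimization relaxation of integer linear optimization. arXiv:2203.04557.
- [KW] S. Kuhlmann, R. Weismantel. A threshold phenomenon for the shortest lattice vector problem in the infinity norm. 2026.
- [KX] S. Kuhlmann, L. Xu. Sharp proximity bounds for integer programs with few rows. arXiv:2611.14052.
- [LPSX] J. Lee, J. Paat, I. Stallknecht, L. Xu. Polynomial upper bounds on the number of differing columns of Δ-modular integer programs. arXiv:2105.08160.
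- [MNSZ] E. Mossel, J. Niles-Weed, N. Sun, I. Zadik. A second moment proof of the spread lemma. arXiv:2209.11347.
- [MW] M. Meyer, M. Woodroofe. On the degrees of freedom in shape-restricted regression. *Ann. Statist.* 28 (2000).
- [N] J. Nash. Non-cooperative games. *Ann. of Math.* 54 (1951).
- [PWW] J. Paat, R. Weismantel, S. Weltge. Distances between optimal solutions of mixed-integer programs. arXiv:1801.08751.
- [R] T. Rothvoss. Constructive discrepancy minimization for convex sets. *SIAM J. Comput.* 46 (2017).
- [VC] S. Veselov, A. Chirkov. Integer program with bimodular matrix. *Discrete Optim.* 6 (2009).
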